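\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Finite presentations, orders, and derived length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two embedding theorems. (1) Every countable recursively presented solvable group of derived length $l$ embeds in a finitely presented solvable group of derived length at most $l+2$. This bound is optimal for every $l$. For finitely generated groups it drops to $l+1$. (2) If a recursively presented group has a bi-order with a series of $l$ abelian factors and convex normal terms, then it embeds in a finitely presented bi-orderable solvable group of derived length at most $l+2$.

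Thus the two extra steps of derived length that B.~H.~Neumann and H.~Neumann needed for finite generation already suffice for finite presentation. Both results come from an embedding theorem for recursively presented modules over an arbitrary finitely presented group.
\end{abstract}

\section{Main results}

A countable group, or a countable module over a finitely generated group, is \emph{recursively presented} if it is given by recursively enumerable sets of generators and relations. A homomorphism is \emph{computable} if words for the images of the generators can be found by an algorithm. A subgroup is \emph{recursively enumerable} if the set of words representing its elements is.

Higman \cite{higman} proved that every recursively presented group embeds in a finitely presented one, and Bludov and Glass \cite{bludov-glass} proved a version for left-orderable groups. These constructions do not preserve solvability. On the other hand, B.~H.~Neumann and H.~Neumann \cite{neumanns} embedded every countable solvable group of derived length $l$ in a two-generated solvable group of derived length at most $l+2$. Such an embedding can preserve orders \cite{neumann} and, as Darbinyan \cite{darbinyan} showed, recursive presentability. The overgroups are subgroups of wreath products and are not finitely presented in general. Our first theorem gives finite presentability with the same bound.

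\begin{theorem}\label{thm-solvable}
Let $H$ be a countable recursively presented solvable group of derived length $l\geq 1$.
\begin{enumerate}[label=(\alph*)]
\item $H$ embeds in a finitely presented solvable group of derived length at most $l+2$.
\item If $H$ is finitely generated, then it embeds in a finitely presented solvable group of derived length at most $l+1$.
\end{enumerate}
There is no $l$ for which the bound in (a) can be lowered.
\end{theorem}

The closest earlier results concern special classes. Baumslag \cite{baumslag2} and Remeslennikov \cite{remeslennikov} showed that every finitely generated metabelian group embeds in a finitely presented metabelian group. Thomson \cite{thomson} proved the corresponding statement for solvable linear groups. Baumslag and Remeslennikov asked whether a finitely generated free solvable group of derived length $3$ embeds in any finitely presented solvable group \cite[Problem S8]{problems}.

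For the second theorem we need a name for the orders that are compatible with a solvable series. All orders are linear, and orders on abelian groups are translation invariant.

\begin{definition}[ordered series]
An \emph{ordered series of length $l$} in a group $H$ is a chain $H=H_0\geq H_1\geq\dots\geq H_l=1$ of normal subgroups with abelian factors, together with an order on each factor that is invariant under conjugation by $H$.
\end{definition}

An ordered series defines a bi-order on $H$: an element of $H_i\setminus H_{i+1}$ has the sign of its image in $H_i/H_{i+1}$. The bi-orders obtained in this way are exactly those that have a finite series of convex normal subgroups with abelian factors. Every bi-orderable metabelian group has an ordered series of length $2$, through the isolator of its derived subgroup. The derived series of a free solvable group can be made into an ordered series. The two examples of derived length $3$ in \cite{darbinyan} also have ordered series.

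\begin{theorem}\label{thm-ordered}
Let $H$ be a countable recursively presented group with an ordered series of length $l\geq 1$. Then $H$ embeds in a finitely presented group $G$ with an ordered series of length $l+2$. In particular, $G$ is bi-orderable and solvable of derived length at most $l+2$. If the terms of the given series are recursively enumerable, then the bi-order of $G$ can be chosen to extend that of $H$.
\end{theorem}

No computability assumption is made on the orders. For free solvable groups we obtain a positive answer to the question above in the following form.

\begin{corollary}
A free solvable group of finite rank and derived length $l$ embeds in a finitely presented solvable group of derived length at most $l+1$, and in a finitely presented bi-orderable solvable group of derived length at most $l+2$.
\end{corollary}

Since the theorems allow infinitely many generators, one overgroup serves for all $H$.

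\begin{corollary}\label{cor-universal}
For each $l\geq 1$ there is a finitely presented solvable group of derived length $l+2$ that contains every recursively presented solvable group of derived length at most $l$. There is also a finitely presented bi-orderable solvable group of derived length at most $l+2$ that contains every recursively presented group with an ordered series of length $l$.
\end{corollary}

Two problems are not settled here. We do not know whether the bound in Theorem \ref{thm-solvable}(b) is optimal for $l\geq 3$. Also, some bi-orderable solvable groups have periodic abelianization \cite{bkr}, and these have no ordered series.

\begin{question}
Does $\Z\wr(\Z\wr\Z)$ embed in a finitely presented solvable group of derived length $3$? Does every recursively presented bi-orderable solvable group embed in a finitely presented bi-orderable solvable group?
\end{question}

\subsection{Modules and finitely presented extensions}

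We embed a solvable group one abelian factor at a time, using the next theorem. The group $Q$ in it need not be solvable.

\begin{theorem}\label{thm-module}
Let $Q$ be a finitely presented group and $M$ a countable recursively presented $\Z Q$-module. There are a group $D$, a $\Z[Q\times D]$-module $W$, and a computable embedding $M\hookrightarrow W$ of $\Z Q$-modules with the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{fp} The group $W\rtimes(Q\times D)$ is finitely presented.
\item\label{length} $D$ has an ordered series of length $3$, and of length $2$ if $Q$ is trivial.
\item\label{sum} As a $\Z Q$-module, $W=M\oplus W'$, where $W'$ is a direct sum of copies of $M$ and of $\Z Q$.
\item\label{order} If $Q$ is bi-orderable, then every $Q$-invariant order on $M$ extends to a $(Q\times D)$-invariant order on $W$.
\end{enumerate}
\end{theorem}

\begin{remark}
The auxiliary group $D$ commutes with $Q$. Once $Q$ has derived length at least $3$, passing to $Q\times D$ does not increase the derived length, so each further abelian factor costs just one step.
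\end{remark}

The proof has two parts. First we embed $M$ in a finitely presented module. This part adapts Kharlampovich's simulation of Minsky machines in solvable groups \cite{kharlampovich,kms}, with a commutator argument of Abels's type \cite{abels} and Conway's coding by arithmetic progressions \cite{conway}. A finite presentation of a module does not give one of the split extension, because infinitely many commutation relations remain. The second part deals with these. It uses a module modeled on the semi-infinite wedge space (see \cite{kac-raina}), in which all commutation relations follow from finitely many. Baumslag's induction \cite{baumslag1} is used in Lemma \ref{lem-relations}.

\section{Proof of Theorem \ref{thm-solvable}}

The following is a form of the Magnus embedding \cite{magnus}. We write $I_H$ for the augmentation ideal of $\Z H$.

\begin{lem}\label{lem-magnus}
Let $H$ be recursively presented, let $Q$ be finitely presented, and let $\phi:H\to Q$ be a computable homomorphism with abelian kernel $M$. Then $\widehat M=\Z Q\otimes_{\Z H}I_H$ is a recursively presented $\Z Q$-module, and
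$h\mapsto (1\otimes(h-1),\phi(h))$ is a computable embedding of $H$ in $\widehat M\rtimes Q$.
\end{lem}

\begin{proof}
The module $\widehat M$ has generators $d(h)=1\otimes (h-1)$, $h\in H$, and defining relations $d(hh')=d(h)+\phi(h)d(h')$. Indexing the generators by words gives a recursive presentation. The relations also show that the map is a homomorphism.

Put $\bar H=\phi(H)$ and $M_1=\Z\bar H\otimes_{\Z H}I_H$. There is a standard exact sequence
\begin{equation}\label{eq-magnus}
0\longrightarrow M\longrightarrow M_1\stackrel{\rho}{\longrightarrow} I_{\bar H}\longrightarrow 0,
\end{equation}
in which $m\mapsto 1\otimes(m-1)$ and $\rho(1\otimes(h-1))=\phi(h)-1$ \cite[Section VI.6]{hilton-stammbach}. Moreover,
\begin{equation}\label{eq-induced}
\widehat M=\Z Q\otimes_{\Z\bar H}M_1=\bigoplus_{q\bar H\in Q/\bar H}qM_1 .
\end{equation}
So the map is injective on $M$, and hence on $H$.
\end{proof}

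Suppose that $H/H^{(i)}$ embeds computably in a finitely presented solvable group $Q$ of derived length $k$. Apply Lemma \ref{lem-magnus} to the recursively presented group $H/H^{(i+1)}$, and Theorem \ref{thm-module} to $\widehat M$. This gives a computable embedding of $H/H^{(i+1)}$ in the finitely presented group $W\rtimes(Q\times D)$. Its derived length is at most $\max(k,3)+1$, and at most $3$ if $Q$ is trivial.

Starting with $i=0$ and $Q=1$ gives part (a). If $H$ is finitely generated, start instead with an embedding of $H/H''$ in a finitely presented metabelian group \cite{baumslag2,remeslennikov}. This gives part (b).

For optimality, let $H$ be the group of rational upper unitriangular matrices of size $2^l$. It is recursively presented, has derived length $l$, and is generated by divisible subgroups. If $H\leq G$ with $G$ finitely generated, then $G/G''$ is residually finite by Hall's theorem \cite{hall}. Hence $H\leq G''$, and $G$ cannot have derived length less than $l+2$.

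\section{Proof of Theorem \ref{thm-ordered}}

We order a direct sum of ordered abelian groups by \emph{ranking} its summands: the sign of an element is the sign of its nonzero component of highest rank. For example, if $Q$ is bi-ordered, this gives a $Q$-invariant order on $\Z Q$, and so on every free $\Z Q$-module.

\begin{lem}\label{lem-series}
A recursively presented group $H$ has recursively enumerable normal subgroups $H=H^{[0]}\geq H^{[1]}\geq\cdots$ whose factors are abelian and have $H$-invariant orders, such that every homomorphism from $H$ to a group with an ordered series $(G_i)$ maps $H^{[i]}$ into $G_i$.
\end{lem}

\begin{proof}
Suppose that $N=H^{[i]}$ has been defined. Call $X\subseteq N$ a cone if it is a submonoid, contains $[N,N]$, is invariant under conjugation by $H$, and satisfies $X\cup X^{-1}=N$. Let $H^{[i+1]}$ be the intersection of all cones. The inverse of a cone is a cone, so this is also the intersection of the normal subgroups $X\cap X^{-1}$. Thus $N/H^{[i+1]}$ embeds in a product of ordered $H$-modules, which can be ordered lexicographically along a well-ordering of its factors.

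Cones are the models of a recursively enumerable set of propositional formulas in the variables ``$w\in X$'', where $w$ runs through the words representing elements of $N$. By compactness, the set of variables implied by these formulas is recursively enumerable. So $H^{[i+1]}$ is recursively enumerable.

Finally, if a homomorphism maps $N$ into $G_i$, then the non-negative elements of $G_i/G_{i+1}$ pull back to a cone, and so do the non-positive ones. Hence $H^{[i+1]}$ is mapped into $G_{i+1}$.
\end{proof}

If $H$ has an ordered series of length $l$, then $H^{[l]}=1$. So it suffices to prove Theorem \ref{thm-ordered} for a series $(H_i)$ with recursively enumerable terms. Then each $H/H_i$ is recursively presented.

Call a subgroup $K\leq G$ \emph{relatively convex} if the set $G/K$ has a $G$-invariant order. This relation is transitive: for $K\leq K'\leq G$, compare two cosets first in $G/K'$ and then within a fiber, which is a translate of $K'/K$.

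We show by induction on $i\geq 1$ that $H/H_i$ has a computable, order-preserving embedding, with relatively convex image, in a finitely presented group with an ordered series of length $i+2$. Let $\bar H=H/H_i\leq Q$ be the embedding already constructed, where $Q=1$ for $i=0$. Put $K=H/H_{i+1}$ and $M=H_i/H_{i+1}$. Lemma \ref{lem-magnus} and Theorem \ref{thm-module} give
\begin{equation}\label{eq-chain}
K\leq M_1\rtimes\bar H\leq \widehat M\rtimes\bar H\leq\widehat M\rtimes Q\leq W\rtimes Q\leq G=W\rtimes(Q\times D).
\end{equation}

Order $M_1$ by means of \eqref{eq-magnus}, with $M$ convex and $I_{\bar H}$ ordered as a subgroup of $\Z\bar H$. Order $\widehat M$ by ranking the summands of \eqref{eq-induced} according to an invariant order on $Q/\bar H$. This order is $Q$-invariant, so it extends to $W$ by part \ref{order} of Theorem \ref{thm-module}. The termwise product of the ordered series of $Q$ and $D$, followed by $W$, is an ordered series of $G$. By part \ref{length}, its length is $i+3$. An element of $K\setminus M$ has the sign of its image in $Q$, and an element of $M$ has its sign in $W$. So the embedding preserves the order.

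It remains to see that each subgroup in \eqref{eq-chain} is relatively convex in the next. The group $M_1\rtimes\bar H$ acts on $\Z\bar H$ by the order-preserving maps $z\mapsto\rho(m)+hz$, and by \eqref{eq-magnus} the stabilizer of $-1$ is $K$. The other four coset spaces are $\widehat M/M_1$, $Q/\bar H$, $W/\widehat M$ and $D$. They have invariant orders by \eqref{eq-induced}, the induction hypothesis, part \ref{sum} and part \ref{length}, respectively. This proves Theorem \ref{thm-ordered}.

For Corollary \ref{cor-universal}, let $H$ be the direct sum of the groups in an effective list of all recursive presentations. Apply Theorem \ref{thm-solvable} to $H/H^{(l)}$ and Theorem \ref{thm-ordered} to $H/H^{[l]}$. A summand of the relevant kind embeds in the quotient, because the projection onto that summand factors through the quotient.

\section{Proof of Theorem \ref{thm-module}}

We write ${}^gx=gxg^{-1}$. Unadorned tensor products and all exterior powers are over $\Z$. Three facts will be used repeatedly.

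\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} If a finitely generated group maps onto a finitely presented group, then every normal generating set of the kernel contains a finite one. In particular, if $V$ is a $\Z\Gamma$-module and $V\rtimes\Gamma$ is finitely presented, then $V$ is a finitely presented module.
\item\label{F2} (Bieri and Strebel \cite{bieri-strebel}.) Let $T$ be a finitely generated abelian group and $V$ a finitely generated $\Z T$-module. If $V\otimes V$ is finitely generated under the diagonal action of $T$, then $V\rtimes T$ is finitely presented.
\item\label{F3} Let $V$ be an ordered abelian group and $R$ a subring of $\Z((t))$. Then $R\otimes V$ embeds in $V((t))$, and is ordered by the sign of the lowest coefficient. This order is preserved by the order automorphisms of $V$ and by the units of $R$ with lowest coefficient $1$. By iteration, $R^{\otimes k}\otimes V$ is ordered too.
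\end{enumerate}

\subsection{A finitely presented module containing $M$}

\begin{lem}\label{lem-machine}
There is a $\Z Q$-module $M^+$ with generators $c_{j,n}$, where $j$ lies in a finite set and $n\in\Z$, defined by the relations $c_{j,0}=0$ and finitely many families
\begin{equation}\label{eq-family}
\sum_i\lambda_i\,c_{j_i,\,a_in+b_i}=0\quad(n\in\Z),\qquad \lambda_i\in\pm Q,\quad a_i\geq 1,\quad b_i\in\Z,
\end{equation}
such that $M^+$ is a direct sum of copies of $M$ and $\Z Q$, and the inclusion of one summand $M$ is computable.
\end{lem}

\begin{proof}
List all $\Z Q$-combinations of the generators of $M$ as $m_0,m_1,\dots$. Then $M$ is presented by the true relations of the forms $m_r+m_{r'}-m_{r''}=0$ and $qm_r-m_{r'}=0$, where $q$ runs through a finite generating set of $Q$. The true relations of each form make up a nonempty recursively enumerable set. So $M$ is presented by finitely many families
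\begin{equation}\label{eq-recursive}
\sum_i\lambda_im_{h_i(r)}=0\qquad(r\geq 0),
\end{equation}
with total recursive functions $h_i$.

Choose a deterministic counter machine \cite{minsky}, with $k\geq 2$ counters and a halting state $j_0$, that takes the configuration $(j_i;r,0,\dots,0)$ to $(j_0;h_i(r),0,\dots,0)$ for every $i$ and $r$. Take the free $\Z Q$-module on all configurations and identify each configuration with its successor. The result is free on the equivalence classes. By determinism, distinct halting configurations are inequivalent. Now impose $\sum_i\lambda_i(j_i;r,0,\dots,0)=0$ for each family \eqref{eq-recursive} and each $r$. We obtain the direct sum of $M$ and a free module, with $m_r=(j_0;r,0,\dots,0)$.

Take distinct primes $p_1,\dots,p_k$, and one copy of this module for each integer $u$ prime to $p_1\cdots p_k$. Denote the configuration $(j;r_1,\dots,r_k)$ of the copy $u$ by $c_{j,n}$, where $n=up_1^{r_1}\cdots p_k^{r_k}$, and put $c_{j,0}=0$. An instruction that increases counter $i$ becomes $c_{j,n}=c_{j',p_in}$. An instruction that tests and decreases it becomes $c_{j,p_in}=c_{j',n}$ together with $c_{j,p_in+b}=c_{j'',p_in+b}$ for $0<b<p_i$. The remaining relations say that $\sum_i\lambda_ic_{j_i,n}=0$ for $n$ in the residue classes prime to $p_2\cdots p_k$. All of these have the form \eqref{eq-family}.
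\end{proof}

Put $y=x(1-x)$ and $S=\Z[x,y^{-1}]$. The ring $S$ is free over $\Z[y^{\pm1}]$ with basis $1,x$. It is spanned by the group of units $U=\langle x,1-x\rangle$. The image of $\Z U$ in $S\otimes S$ under the diagonal contains $x\otimes x$, $x\otimes 1+1\otimes x$ and $(y\otimes y)^{-1}$, so $S\otimes S$ is finite over it. By \ref{F2}, all the groups $S^d\rtimes U$ are finitely presented. Let $B=S\rtimes U$. By \ref{F3}, applied to $S\subset\Z((x))$, it has an ordered series of length $2$.

The group $B^2$ acts on $E=S[\eps,\eps']/(\eps^2,\eps'^2)$ as follows. In the first factor, $r\in S$ acts as multiplication by $1+r\eps$, and $u\in U$ multiplies $S+S\eps'$ by $u^{-1}$ and fixes $\eps E$ pointwise. The second factor acts in the same way with $\eps$ and $\eps'$ interchanged. So $B^4$ acts on $E\otimes E$.

\begin{lem}\label{lem-gadget}
The group $(E\otimes E)^d\rtimes B^4$ is finitely presented for every $d$.
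\end{lem}

\begin{proof}
We first treat $E^d\rtimes B^2$. Let $X=\{\alpha(r)\}$ and $X'=\{\alpha'(r)\}$ be the two copies of $S$ in $B^2$. Let $E_0,E_1,E_2$ be $S^d,\eps S^d,\eps'S^d$, with elements $e_i(v)$, $v\in S^d$. An element $(u,u')\in U^2$ acts on these five groups by the scalars $u$, $u'$, $(uu')^{-1}$, $u'^{-1}$, $u^{-1}$. Each of the five split extensions by $U^2$ is finitely presented. Amalgamate them along $U^2$ and impose
\begin{gather*}
[X,X']=[X,E_1]=[X',E_2]=[E_i,E_j]=1\quad(i\neq j),\\
{}^{\alpha(r)}e_0(v)=e_0(v)e_1(rv),\qquad {}^{\alpha'(r)}e_0(v)=e_0(v)e_2(rv).
\end{gather*}
Each relation has two parameters, which $U^2$ multiplies by independent units. Since $U$ spans $S$, the relations follow from the finitely many in which each parameter is $1$ or a standard basis vector.

In the resulting group put $z(r,v)=e_1(v)^{-1}\cdot{}^{\alpha'(r)}e_1(v)$ and $z'(r,v)=e_2(v)^{-1}\cdot{}^{\alpha(r)}e_2(v)$. Conjugating $e_0(v)$ by $\alpha(r)$ and $\alpha'(r')$ in both orders gives $z(r',rv)=z'(r,r'v)$. Hence $z(r,v)=z'(r,v)=\zeta(rv)$, where $\zeta(v)=z(1,v)$. The element $\zeta(v)$ lies in $\langle X',E_1\rangle$, so it commutes with $X$ and $E_2$. By symmetry it commutes with $X'$ and $E_1$. Conjugating $[e_0(w),e_1(v)]=1$ by $\alpha'(1)$ shows that it commutes with $E_0$. It follows that $\zeta$ is additive, and the formula $z(r,v)=\zeta(rv)$ shows that $U^2$ fixes its values. With $\zeta(v)$ in the role of $\eps\eps'v$, we have recovered all the relations of $E^d\rtimes B^2$. So this group is finitely presented.

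Let $\mathcal R(e)$ be a finite set of relations that presents $E\rtimes B^2$ as a quotient of $B^2*\langle e\rangle$, where $e$ is the element $1\in E$. By the case $d=2$ and \ref{F1}, there is a finite $F\subset B^2$ such that $\mathcal R(e)$, $\mathcal R(e')$ and $[e,{}^ge']=1$ for $g\in F$ imply $[e,{}^ge']=1$ for all $g\in B^2$.

Adjoin letters $w_1,\dots,w_d$ to $B^2\times B^2$. Impose $\mathcal R(w_i)$ for both factors, and $[w_i,{}^{(g,g')}w_j]=1$ for $g,g'\in F$. Conjugation by one factor preserves the relations $\mathcal R$ for the other. So the commutation extends first to all $g$, and then to all $g'$. The normal closure of the $w_i$ is therefore abelian, and as a module it has the presentation of $(E\otimes E)^d$.
\end{proof}

\begin{lem}\label{lem-omega}
For some $d$, there is a quotient $\Omega$ of $\Z Q\otimes(E\otimes E)^d$ by a finitely generated $\Z[Q\times B^4]$-submodule, and a computable embedding $M\hookrightarrow\Omega$, for which parts \ref{sum} and \ref{order} of Theorem \ref{thm-module} hold with $W=\Omega$ and $D=B^4$.
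\end{lem}

\begin{proof}
Number the terms of all the families \eqref{eq-family} together by $i=1,\dots,d$. We may assume that every $j$ occurs among the $j_i$. Write $S\otimes S=S_1\otimes S_2$, with $x_k,y_k\in S_k$. Let $N$ be the free $(\Z Q\otimes S_1\otimes S_2)$-module on $w_1,\dots,w_d$. Then $\Z Q\otimes(E\otimes E)^d$ is a sum of sixteen copies of $N$, indexed by pairs $(\mu_1,\mu_2)$ with $\mu_k\in\{1,\eps,\eps',\eps\eps'\}$. Call $k$ \emph{frozen} in a summand if $\mu_k=\eps\eps'$. Define $\Omega$ by the following relators, placed in the indicated summands:
\[
\begin{array}{lll}
\text{(i)} & (y_2-y_1^{a_i})w_i & \text{in }(1,1),\\[2pt]
\text{(ii)} & w_i-w_{i'},\ \text{whenever } j_i=j_{i'}, & \text{in }(1,\eps\eps'),\\[2pt]
\text{(iii)} & \sum_i\lambda_iy_1^{b_i}w_i,\ \text{for each family \eqref{eq-family}}, & \text{in }(\eps\eps',1),\\[2pt]
\text{(iv)} & w_i & \text{in }(\eps\eps',\eps\eps').
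\end{array}
\]
The $k$-th copy of $B^2$ generates all $E$-multiples of an element with $\mu_k=1$, and fixes an element with $\mu_k=\eps\eps'$. So $\Omega$ is a sum of sixteen quotient $\Z Q$-modules of $N$. In each of them the $(S_1\otimes S_2)$-multiples of (i) vanish. In addition, the $S_1$-multiples of (ii) vanish if $2$ is frozen, the $S_2$-multiples of (iii) vanish if $1$ is frozen, and (iv) vanishes if both are. We describe these quotients.

\emph{Neither index is frozen.} The quotient is $\bigoplus_i\Z Q\otimes S_{(a_i)}w_i$, where $S_{(a)}=(S_1\otimes S_2)/(y_2-y_1^a)$ is free over $\Z[y_1^{\pm1}]$ with basis $1,x_1,x_2,x_1x_2$. The equation $x(1-x)=y$ has two roots $y+\cdots$ and $1-y-\cdots$ in $\Z[[y]]$, and their difference is a unit. So $S_{(a)}$ embeds in $\Z((y_1))^4$, and every coordinate of $x_k$ and of $1-x_k$ has lowest coefficient $1$.

\emph{Exactly one index is frozen.} Let $k$ be the other index. The quotient is free over $\Z Q\otimes S_k$. Indeed, $S_{(a)}$ has the $S_1$-basis $1,x_2$, so (ii) only identifies basis vectors. Also, for each $b$ it has the $S_2$-basis $y_1^n,x_1y_1^n$, $b\leq n<b+a$. So the relators (iii) involve disjoint sets of basis vectors, with invertible coefficients.

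\emph{Both indices are frozen.} Modulo (i), the module $N$ has the $\Z Q$-basis $\beta y_1^nw_i$, where $\beta\in\{1,x_1,x_2,x_1x_2\}$ and $n\in\Z$. The other relators are the $w_i$ and
\[
\beta y_1^n(w_i-w_{i'})\quad(\beta=1,x_1),\qquad \beta\sum_i\lambda_iy_1^{a_in+b_i}w_i\quad(\beta=1,x_2).
\]
The part with $\beta=1$ is $M^+$, with $c_{j_i,n}=y_1^nw_i$. Each of the other three parts has relators of at most one kind, and is free as before.

This gives the embedding and part \ref{sum}. For part \ref{order}, order the last summand as a direct sum of copies of $M$ and $\Z Q$, and the others by \ref{F3}. The group $U^4$ acts on each summand as multiplication by elements of $U$ in the unfrozen $S_k$, so $Q\times U^4$ preserves these orders. Rank the sixteen summands so that a smaller total degree of $(\mu_1,\mu_2)$ means a higher rank. The subgroup $S^4\leq B^4$ acts trivially on each summand modulo those of lower rank, so it preserves the order as well.
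\end{proof}

If $Q$ is trivial, then $\Omega\rtimes B^4$ is finitely presented by Lemma \ref{lem-gadget}, and Theorem \ref{thm-module} is proved in this case. In general, put
\[
Q_1=Q\times B^4,\qquad V=\Z Q_1\oplus\Omega,\qquad v_0=(1,0)\in V.
\]
By Lemma \ref{lem-gadget} and \ref{F1}, $V$ is a finitely presented $\Z Q_1$-module. Fix a finite generating set $Y$ of $V$ that contains $v_0$, and contains $gv_0$ for all $g$ in a finite symmetric generating set of $Q_1$. Since $v_0$ generates a free summand, there are $\Z Q_1$-endomorphisms $\theta_0=\mathrm{id},\theta_1,\dots,\theta_m$ of $V$ with $Y=\{\theta_av_0\mid 0\leq a\leq m\}$.

\subsection{The group $D$}

Define $g_0=t$ and $g_{i+1}=g_0\cdots g_i+1$ in $\Z[t]$. These polynomials are monic and pairwise comaximal. Also $g_1=1+t$, and $g_i(0)=1$ for $i\geq 1$. Put
\[
R_+=\Z[t,g_1^{-1},\dots,g_7^{-1}],\quad R=R_+[t^{-1}],\quad T_+=\langle g_1,\dots,g_7\rangle,\quad T=\langle t\rangle\times T_+.
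\]
The group $T_+$ spans $R_+$, and $T$ spans $R$. In $\Z((t))$ every element of $T$ has lowest coefficient $1$. The additive group of $R$ is free, since it is the union of the groups $(g_0\cdots g_7)^{-k}\Z[t]$, which have free successive quotients. For every $n$ we have $R=\bigoplus_{j<n}\Z t^j\oplus t^nR_+$.

\begin{lem}\label{lem-tame}
For $k\leq 8$, the module $R^{\otimes k}$ is finitely generated under the diagonal action of $T$.
\end{lem}

\begin{proof}
The ring $R^{\otimes k}$ is a finitely generated domain, a localization of $\Z[t_1,\dots,t_k]$. It suffices to show that it is integral over the image of $\Z T$. Let $\nu$ be a valuation of its fraction field that is non-negative on that image. Then $\sum_j\nu(g_i(t_j))=0$ for $i=0,\dots,7$.

If $\nu(t_j)<0$, then all eight values $\nu(g_i(t_j))$ are negative. Otherwise all are non-negative, and at most one is positive, by comaximality. So an index $j$ of the first kind would require eight indices of the second kind, which is impossible. Therefore all $\nu(g_i(t_j))$ are zero, and $\nu$ is non-negative on $R^{\otimes k}$.
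\end{proof}

Let $\Phi$ be the free $R$-module on letters $\psi_{a,b}$, where $0\leq a\leq m$ and $1\leq b\leq 4$. Let $\Phi_n$ be the $R_+$-span of the $t^n\psi_{a,b}$. Put
\[
\Psi=\Phi\oplus Re_1\oplus\dots\oplus Re_8,\qquad \Psi_i=\Phi\oplus Re_i,\qquad O_i=Te_i+\Phi .
\]
Let $L_i\cong\Phi\rtimes T$ be the group of $R$-automorphisms of $\Psi$ that send $e_i$ into $O_i$ and fix all the other basis vectors. It acts transitively on $O_i$, and $O_i$ generates the abelian group $\Psi_i$. Put $L=L_1\times\dots\times L_8$. Together with the scalar action of $T$, this gives an action of
\[
T\times L=\langle t\rangle\times P,\qquad\text{where } P=T_+\times L,
\]
on $\Psi$, and so on its exterior algebra $\Lambda$ over $\Z$. We write $g(c)$ for the image of $c$ under $g\in T\times L$.

For a quadruple $I=(i_1,\dots,i_4)$ of distinct indices, let $\Psi_I=\Psi_{i_1}\times\dots\times\Psi_{i_4}$, and define $O_I$ likewise. A \emph{block} is a product $v_1v_2v_3v_4\in\Lambda$ with $(v_1,\dots,v_4)\in\Psi_I$ for some $I$. In particular, a block may have any number of factors from $\Phi$. We use the following notation.
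\begin{itemize}
\item $A$ is the additive group generated by the blocks.
\item $\Sigma$ is the set of blocks coming from the sets $O_I$. It generates $A$, is a finite union of $L$-orbits, and satisfies $\Sigma=-\Sigma=t(\Sigma)$.
\item $K_n\leq A$ is generated by the blocks with a factor in $\Phi_n$.
\item $\kappa_a=\psi_{a,1}\psi_{a,2}\psi_{a,3}\psi_{a,4}$, and $\kappa=\kappa_0$.
\item $C$ is the subring of $\Lambda$ generated by $1$ and $A$. It is commutative.
\end{itemize}
By a \emph{basis} of $\Psi$ we mean a union of $\Z$-bases of $\Phi$ and of the $Re_i$. For any basis, $C$ is freely spanned by the exterior monomials of degree $4s$, $s\geq 0$, that have at most $s$ factors from each $Re_i$.

Define
\[
D_0=A\rtimes(T\times L)=(A\rtimes T)\rtimes L,\qquad D=B^4\times D_0,\qquad\Gamma=Q\times D=Q_1\times D_0 .
\]
Antisymmetrization embeds $A$ in $\Psi^{\otimes 4}$ and $A\otimes A$ in $\Psi^{\otimes 8}$. Since $\Z T$ is Noetherian, Lemma \ref{lem-tame} and \ref{F2} show that $A\rtimes T$ and $L$ are finitely presented. Hence so is $\Gamma$.

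The group $D_0$ has a normal series with factors $T^9$, $\Phi^8$ and $A$. The first is central in the corresponding quotient and torsion-free, and the second is ordered by \ref{F3}. The third is the direct sum of the groups $\Lambda^{4-|Z|}(\Phi)\otimes\bigotimes_{i\in Z}Re_i$, over the sets $Z$ of at most four indices. Each of these embeds in a finite sum of copies of $R^{\otimes4}$ and is ordered by \ref{F3}. Giving higher rank to larger $|Z|$ yields an invariant order on $A$. This proves part \ref{length}.

\subsection{Relations in the ring $C$}

The exponential series defines a homomorphism from $A$ to the units of $\Lambda\otimes\mathbb Q$. It sends a block $q$ to $1+q$, so its values lie in $C$. Write $[q]$ for the element of the group ring $\Z A$ that corresponds to $q\in A$. We obtain a surjective, $(T\times L)$-equivariant ring homomorphism $\exp:\Z A\to C$. Let $J$ be its kernel.

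\begin{lem}\label{lem-relations}
There are a finite set $J_0\subset J$, a $\langle t\rangle$-invariant ideal $J'$ contained in the ideal generated by $L(J_0)$, and an element $\tilde\kappa\in\Z A$ with $\exp\tilde\kappa=\kappa$, with the following property. For all $c\in J$ and $n\in\Z$ there is $r$ such that
\[
c\cdot t^n(\tilde\kappa)\,t^{n+1}(\tilde\kappa)\cdots t^{n+r}(\tilde\kappa)\in J'.
\]
\end{lem}

\begin{proof}
\emph{Step 1: additivity.} Let $J_1\subseteq J$ be the ideal generated by all elements
\begin{equation}\label{eq-additive}
([v\eta]-1)([v'\eta]-1),\qquad v,v'\in\Psi_i,\quad \eta\in O_{i_2}O_{i_3}O_{i_4},
\end{equation}
where $i,i_2,i_3,i_4$ are distinct. It is $(T\times L)$-invariant. We claim that it lies in the ideal generated by finitely many $L$-orbits of elements of $J$.

Using $L$, we may assume that $\eta=e_{i_2}e_{i_3}e_{i_4}$. Take a fifth index $j$. Factor out the $L$-orbits of $([v\eta]-1)([v'\eta]-1)$ for $(v,v')=(e_i,e_i)$, $(e_i,te_i)$, $(e_i,e_j)$. These three elements lie in $J$. Write $v\sim v'$ if the expression vanishes in the quotient. This relation is symmetric and invariant under $L_i\times L_j$, and for fixed $v$ the set of all $v'\sim v$ is a subgroup. Hence $\Psi_i\sim\Psi_j$, and in particular $\Psi_i\sim\Phi$.

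Suppose that $t^ae_i\sim t^be_i$ whenever $|a-b|\leq k$, where $k\geq 1$. Applying $1+t$ gives $(1+t)e_i\sim(t^k+t^{k+1})e_i$. Three of the four pairs of terms are related, so $e_i\sim t^{k+1}e_i$. By induction, $\Z[t]e_i\sim\Z[t]e_i$. Applying $T$ gives $Re_i\sim Re_i$, and the claim follows.

\emph{Step 2: multilinear notation.} In $C'=\Z A/J_1$, the element $[v_1v_2v_3v_4]-1$ is additive in any one variable $v_k\in\Psi_{i_k}$ when the other three lie in their sets $O_i$. So its restriction to $O_I$ extends uniquely to a multi-additive map $\delta_I:\Psi_I\to C'$. By uniqueness, $\delta_I$ is $(T\times L)$-equivariant, $\exp\delta_I(v)=v_1v_2v_3v_4$, and a simultaneous permutation of $I$ and $v$ multiplies $\delta_I(v)$ by its sign. If $v_k\in\Phi$, then $\delta_I(v)$ does not depend on $i_k$. Indeed, it equals $[v_1v_2v_3v_4]-1$ when the other entries lie in their sets $O_i$.

Call a quadruple \emph{pure} if each entry lies in $\Phi$ or in some $Re_i$, and no $Re_i$ is used twice. For pure $v$ we may write $\delta(v)$ without naming $I$. These elements generate the ring $C'$.

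\emph{Step 3: exchanges.} Let $J'/J_1$ be the ideal of $C'$ generated by
\begin{gather}
\delta(v_1,v_2,v_3,v_4)\,\delta(w_1,w_2,w_3,w_4)+\delta(w_1,v_2,v_3,v_4)\,\delta(v_1,w_2,w_3,w_4),\label{eq-exchange}\\
\delta(v_1,v_2,v_3,v_4)\,\delta(v_1,w_2,w_3,w_4),\label{eq-repeat}
\end{gather}
where all the quadruples shown are pure. Then $J'\subseteq J$, and $J'$ is $\langle t\rangle$-invariant.

Fix, in one of finitely many ways, the summand of $\Psi$ in which each entry of \eqref{eq-exchange} lies. Give each entry from $\Phi$ an index $j$ that no other entry uses, and let that entry range over all of $\Psi_j$. This is possible because there are eight indices. The expression becomes a multi-additive map into $J/J_1$. Its domain is a product of groups $\Psi_j$, each occurring once, and groups $Re_i$, each occurring at most twice. The map is equivariant under the product of these $L_j$ and the subgroups $T\leq L_i$. By Lemma \ref{lem-tame}, the tensor product of the domains is finitely generated over that group. So all values lie in the span of finitely many $L$-orbits of values.

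Treat \eqref{eq-repeat} in the same way, with one index for both occurrences of $v_1$. Modulo the elements \eqref{eq-exchange}, the resulting expression is additive in $v_1$ too, so the same argument applies. Together with Step 1, this gives $J_0$.

\emph{Step 4: conclusion.} Let $\tilde\kappa$ be a lift of $\delta(\psi_{0,1},\dots,\psi_{0,4})$. Given $c\in J$, write its image in $C'$ as a polynomial of degree at most $s$ in the $\delta(v)$, and put $r=3s+1$. Choose a basis of $\Psi$ that contains the vectors $t^j\psi_{0,b}$ for $n\leq j\leq n+r$. Expand $c\cdot t^n(\tilde\kappa)\cdots t^{n+r}(\tilde\kappa)$ into products of elements $\delta(v)$, where the $v$ are pure quadruples of basis vectors. We work modulo $J'$.

In each product, at most $s$ quadruples have an entry outside $\Phi$, and more than $3s$ have none. By exchanges \eqref{eq-exchange} we arrange that each quadruple has at most one entry outside $\Phi$. Further exchanges permute the entries from $\Phi$ arbitrarily. If a basis vector is repeated, we can put two of its occurrences in different quadruples, and the product vanishes by \eqref{eq-repeat}. Two products without repetitions that involve the same vectors are equal up to sign. The sign is the same as in $\Lambda$, because every step is valid in $\Lambda$. Distinct exterior monomials are linearly independent and $\exp c=0$, so the whole sum is zero.
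\end{proof}

\subsection{The module $W$}

Let $W$ be the $C$-module generated by copies $f_n(V)$, $n\in\Z$, of the abelian group $V$, subject to
\begin{equation}\label{eq-W}
K_n\,f_n(v)=0,\qquad t^n(\kappa_a)\,f_{n+1}(v)=f_n(\theta_av)\qquad(v\in V,\ 0\leq a\leq m).
\end{equation}
The group $Q_1$ acts through $V$, and $A$ acts through $\exp$. For $c\in C$ and $p\in P$ put
\[
p\cdot cf_n(v)=p(c)f_n(v),\qquad t\cdot cf_n(v)=t(c)f_{n+1}(v).
\]
These maps respect \eqref{eq-W}. Indeed, $P$ preserves each $\Phi_n$ and acts trivially on $\Phi_n/\Phi_{n+1}$, so it fixes $t^n(\kappa_a)$ modulo $K_{n+1}$. Thus $W$ is a $\Z\Gamma$-module.

Fix bases of the $Re_i$, and let $\mathcal B_n$ consist of these bases and the vectors $t^j\psi_{a,b}$ with $j<n$. Call $j$ the \emph{height} of $t^j\psi_{a,b}$. A monomial in $\mathcal B_n$ that belongs to $C$ is \emph{$n$-reduced} if it is not of the form $\pm\xi\, t^{n-1}(\kappa_a)$ for a monomial $\xi\in C$. We fix the signs of monomials by ordering their factors, those from $\Phi$ by $(j,a,b)$.

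\begin{lem}\label{lem-normal}
$W$ is the direct sum of the groups $\xi f_n(V)\cong V$, where $n\in\Z$ and $\xi$ is $n$-reduced. Parts \ref{sum} and \ref{order} of Theorem \ref{thm-module} hold for the computable embedding $M\leq\Omega\leq V\cong f_0(V)$.
\end{lem}

\begin{proof}
The ring $C/K_nC$ is freely spanned by the monomials in $\mathcal B_n$ that belong to $C$. The module $W$ is the quotient of $\bigoplus_n(C/K_nC)\otimes f_n(V)$ by the span of the elements
\[
\xi\, t^n(\kappa_a)f_{n+1}(v)-\xi f_n(\theta_av),
\]
where $\xi\in C$ is a monomial in $\mathcal B_{n+1}$. If $\xi$ has a factor of height $n$, the second term is zero. In that case the first monomial is zero or has more than four factors of height $n$. Otherwise the first monomial has exactly four such factors, and it determines $a$ and $\xi$. So for each non-reduced monomial there is exactly one rule, which replaces it by zero or by a term of lower degree. This gives the decomposition. Part \ref{sum} follows, by Lemma \ref{lem-omega} and because $\Z Q_1$ is free over $\Z Q$.

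For part \ref{order}, order $V$ by Lemma \ref{lem-omega} and a bi-order of $Q_1$. Group the reduced monomials according to $n$, their part $\pi$ from $\Phi$, and the numbers $d=(d_1,\dots,d_8)$ of their factors from the $Re_i$. Being reduced depends only on these data. So $W$ is a direct sum of groups
\[
W(n,\pi,d)\cong\Lambda^{d_1}(R)\otimes\dots\otimes\Lambda^{d_8}(R)\otimes V\ \leq\ R^{\otimes(d_1+\dots+d_8)}\otimes V,
\]
which we order by \ref{F3}. Rank them by the following criteria, applied in turn: larger $n$; smaller total degree; larger $\sum d_i$; smaller sum of the heights in $\pi$; a fixed order on the pairs $(t^{-n}(\pi),d)$.

The element $t$ permutes the summands, preserving their ranking and their orders. The group $Q_1$ acts through $V$. Modulo summands of lower rank, $A$ acts trivially on $W(n,\pi,d)$, because multiplication by a block raises the degree and reduction lowers $n$. Again modulo summands of lower rank, an element of $P$ multiplies the factors $R$ by elements of $T$, because every other term has smaller $\sum d_i$, a larger sum of heights, or smaller $n$. So the order is $\Gamma$-invariant.
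\end{proof}

\begin{lem}\label{lem-fpmodule}
$W$ is a finitely presented $\Z\Gamma$-module.
\end{lem}

\begin{proof}
Let $\widetilde W$ be the quotient of the finitely presented module $\Z\Gamma\otimes_{\Z Q_1}V$ by the following relations, for $v\in Y$:
\begin{itemize}
\item $v$ is fixed by a finite generating set of $P$, and by the blocks $\psi_{a,b}e_ie_je_k\in A$;
\item $J_0v=0$ and $v=\tilde\kappa\,tv$;
\item $\theta_av=([\kappa_a]-1)\,tv$ for $0\leq a\leq m$.
\end{itemize}
These hold in $W$ for $f_0(v)$, so there is a homomorphism $\widetilde W\to W$. They are $Q_1$-linear, so they hold in $\widetilde W$ for all $v\in V$. In particular, $\widetilde W=\sum_n\Z A\,t^nV$.

Since $L$ fixes $V$ pointwise, the ideal $J'$ annihilates $V$. Being $\langle t\rangle$-invariant, it annihilates $\widetilde W$. For every $r$ we have $t^nv=t^n(\tilde\kappa)\cdots t^{n+r}(\tilde\kappa)\,t^{n+r+1}v$. By Lemma \ref{lem-relations}, $J$ annihilates $\widetilde W$, so $\widetilde W$ is a $C$-module.

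The $P$-orbits of the blocks $\psi_{a,b}e_ie_je_k$ generate $K_0$, so $K_0$ fixes $V$. A block $q$ equals $\exp([q]-1)$ in $C$. Therefore the elements $t^nv$ satisfy the relations \eqref{eq-W}, and $f_n(v)\mapsto t^nv$ defines an inverse $W\to\widetilde W$.
\end{proof}

\subsection{The commutation relations}

It remains to prove part \ref{fp}. Put $f=f_0(v_0)$, $f'=tf$ and $\kappa'=t^{-1}(\kappa)$. We have $f_0(\theta_av_0)=([\kappa_a]-1)f'$, so $f$ generates the $\Z\Gamma$-module $W$. In particular,
\begin{equation}\label{eq-shift}
f=([\kappa]-1)f',\qquad gf\in\Z A\,f'\quad\text{for the chosen generators $g$ of $Q_1$}.
\end{equation}

\begin{lem}\label{lem-absorb}
There is a finitely generated $\Z L$-submodule $K\leq A$ that fixes $f$ and satisfies
\begin{equation}\label{eq-absorb}
[q-\sigma\kappa']f\in\Z K\,f'\qquad\text{for all } q\in\Sigma,\ \sigma\in\{0,1\}.
\end{equation}
\end{lem}

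\begin{proof}
Write $q=q_1q_2q_3q_4$, $\kappa=k_1k_2k_3k_4$ and $\kappa'=k_1'k_2'k_3'k_4'$. The element in question is $(1+q)(1-\sigma\kappa')\kappa f'$. In $\Lambda$ we have
\begin{align*}
q\kappa&=\pm(q_1q_2q_3k_1)(q_4k_2k_3k_4),\\
\kappa'\kappa&=\pm(k'_1k'_2k'_3k_1)(k'_4k_2k_3k_4),\\
q\kappa'\kappa&=\pm(q_1q_2q_3k_1)(k'_1k'_2k'_3k_2)(q_4k'_4k_3k_4).
\end{align*}
Each bracket is a block $b$ with a factor in $\Phi_0$, and so is $\kappa$. Such a block fixes $f$, and multiplication by $b$ is the operator $[b]-1$. Let $K$ be generated by the $L$-orbits of these blocks, for one $q$ from each $L$-orbit in $\Sigma$. Since $L$ fixes $f$, $f'$ and $\kappa'$, the assertion holds for all $q$.
\end{proof}

Let $\widetilde G$ be the quotient of $\Gamma*\langle f\rangle$ by the following finitely many relations, where now $f'={}^tf$. All of them hold in $W\rtimes\Gamma$.
\begin{enumerate}[label=(R\arabic*)]
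\item\label{R1} $f$ commutes with ${}^{-\kappa'}f$, with finitely many generators of $P$, and with finitely many $\Z L$-generators of $K$.
\item\label{R2} $f={}^{\kappa}f'\cdot f'^{-1}$, and for each chosen generator $g$ of $Q_1$ the element ${}^gf$ equals a word in $A$-conjugates of $f'$, as in \eqref{eq-shift}.
\item\label{R3} For $\sigma=0,1$ and one $q$ from each $L$-orbit in $\Sigma$, the element ${}^{q-\sigma\kappa'}f$ equals a word in $K$-conjugates of $f'$, as in \eqref{eq-absorb}.
\item\label{R4} The relators of a finite presentation of the module $W$ on the generator $f$, written as products of conjugates of $f^{\pm1}$, are trivial.
\end{enumerate}
The presentation in \ref{R4} exists by Lemma \ref{lem-fpmodule}. In $\widetilde G$, the group $L$ centralizes $f$, $f'$ and $\kappa'$. Hence all of $K$ centralizes $f$, and
\begin{equation}\label{eq-absorb2}
{}^{q-\sigma\kappa'}f\in\langle\,{}^kf'\mid k\in K\,\rangle\qquad\text{for all }q\in\Sigma,\ \sigma\in\{0,1\}.
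\end{equation}

\begin{lem}\label{lem-commute}
The normal closure of $f$ in $\widetilde G$ is abelian.
\end{lem}

\begin{proof}
We prove by induction on $n$ that $f$ commutes with ${}^{u-\sigma\kappa'}f$ whenever $u$ is a sum of $n$ elements of $\Sigma$ and $\sigma\in\{0,1\}$. For $n=0$ this follows from \ref{R1}.

Assume it for $n$, and let $u$ be such a sum. Since $t(\Sigma)=\Sigma$, conjugating the hypothesis by $t$ shows that $f'$ commutes with ${}^uf'$ and with ${}^{u-\kappa}f'$. So both $f'$ and ${}^\kappa f'$ commute with ${}^uf'$. By \ref{R2}, $f$ commutes with ${}^uf'$. Since $K$ centralizes $f$, the element $f$ commutes with ${}^{u+k}f'$ for all $k\in K$. By \eqref{eq-absorb2}, these elements generate a subgroup that contains ${}^{u+q-\sigma\kappa'}f$ for every $q\in\Sigma$. This completes the induction.

The symmetric set $\Sigma$ generates $A$, so $N_0=\langle\,{}^uf\mid u\in A\,\rangle$ is abelian. Put $N_n=t^nN_0t^{-n}$. By \ref{R2}, the group $N_{n+1}$ contains $N_n$, and contains ${}^gN_n$ for each $g$ in the symmetric generating set of $Q_1$. So $\bigcup_nN_n$ is abelian and is normalized by $A$, $P$, $t$ and $Q_1$. It is therefore the normal closure of $f$.
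\end{proof}

By Lemma \ref{lem-commute}, $\widetilde G$ is the split extension of a cyclic $\Z\Gamma$-module by $\Gamma$. This module maps onto $W$, and by \ref{R4} its generator satisfies the defining relations of $W$. Hence $\widetilde G\cong W\rtimes(Q\times D)$, which proves part \ref{fp} and completes the proof of Theorem \ref{thm-module}.

\begin{thebibliography}{KMS17}

\bibitem[Abe79]{abels} H.~Abels, An example of a finitely presented solvable group, in \emph{Homological Group Theory}, London Math. Soc. Lecture Note Ser. 36 (1979), 205--211.

\bibitem[Bau72]{baumslag1} G.~Baumslag, A finitely presented metabelian group with a free abelian derived group of infinite rank, \emph{Proc. Amer. Math. Soc.} 35 (1972), 61--62.

\bibitem[Bau73]{baumslag2} G.~Baumslag, Subgroups of finitely presented metabelian groups, \emph{J. Austral. Math. Soc.} 16 (1973), 98--110.

\bibitem[BMS02]{problems} G.~Baumslag, A.~G.~Myasnikov and V.~Shpilrain, Open problems in combinatorial group theory, second edition, \emph{Contemp. Math.} 296 (2002), 1--38. Numbering as in the online version.

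\bibitem[BS80]{bieri-strebel} R.~Bieri and R.~Strebel, Valuations and finitely presented metabelian groups, \emph{Proc. London Math. Soc.} (3) 41 (1980), 439--464.

\bibitem[BG09]{bludov-glass} V.~V.~Bludov and A.~M.~W.~Glass, Word problems, embeddings, and free products of right-ordered groups with amalgamated subgroup, \emph{Proc. London Math. Soc.} (3) 99 (2009), 585--608.

\bibitem[BKR09]{bkr} V.~V.~Bludov, V.~M.~Kopytov and A.~H.~Rhemtulla, Normal relatively convex subgroups of solvable orderable groups, \emph{Algebra and Logic} 48 (2009), 163--172.

\bibitem[Con72]{conway} J.~H.~Conway, Unpredictable iterations, in \emph{Proceedings of the 1972 Number Theory Conference}, Univ. of Colorado, Boulder (1972), 49--52.

\bibitem[Dar20]{darbinyan} A.~Darbinyan, Computability, orders, and solvable groups, \emph{J. Symb. Log.} 85 (2020), 1588--1598.

\bibitem[Hal59]{hall} P.~Hall, On the finiteness of certain soluble groups, \emph{Proc. London Math. Soc.} (3) 9 (1959), 595--622.

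\bibitem[Hig61]{higman} G.~Higman, Subgroups of finitely presented groups, \emph{Proc. Roy. Soc. London Ser. A} 262 (1961), 455--475.

\bibitem[HS97]{hilton-stammbach} P.~J.~Hilton and U.~Stammbach, \emph{A Course in Homological Algebra}, second edition, Springer, 1997.

\bibitem[KR87]{kac-raina} V.~G.~Kac and A.~K.~Raina, \emph{Bombay Lectures on Highest Weight Representations of Infinite Dimensional Lie Algebras}, World Scientific, 1987.

\bibitem[Kha82]{kharlampovich} O.~G.~Kharlampovich, A finitely presented solvable group with unsolvable word problem, \emph{Math. USSR-Izv.} 19 (1982), 151--169.

\bibitem[KMS17]{kms} O.~Kharlampovich, A.~Myasnikov and M.~Sapir, Algorithmically complex residually finite groups, \emph{Bull. Math. Sci.} 7 (2017), 309--352.

\bibitem[Mag39]{magnus} W.~Magnus, On a theorem of Marshall Hall, \emph{Ann. of Math.} (2) 40 (1939), 764--768.

\bibitem[Min67]{minsky} M.~L.~Minsky, \emph{Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.

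\bibitem[Neu60]{neumann} B.~H.~Neumann, Embedding theorems for ordered groups, \emph{J. London Math. Soc.} 35 (1960), 503--512.

\bibitem[NN59]{neumanns} B.~H.~Neumann and H.~Neumann, Embedding theorems for groups, \emph{J. London Math. Soc.} 34 (1959), 465--479.

\bibitem[Rem73]{remeslennikov} V.~N.~Remeslennikov, On finitely presented groups, in \emph{Proc. Fourth All-Union Symposium on the Theory of Groups}, Novosibirsk (1973), 164--169.

\bibitem[Tho77]{thomson} M.~W.~Thomson, Subgroups of finitely presented solvable linear groups, \emph{Trans. Amer. Math. Soc.} 231 (1977), 133--142.

\end{thebibliography}

\end{document}
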